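\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bn}{\mathbf n}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dmu}{\,\mathrm d\mu}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The vectorial area system]{Classical solutions to the vectorial area system\\ in mean convex domains}
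\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 35J57, 49N60}

\begin{abstract}
For maps with values in $\R^N$, we show that the Dirichlet problem for the Euler--Lagrange system of $\int\sqrt{1+|Du|^2}$ has a classical solution for all $C^2$ data if and only if the boundary has non-negative mean curvature. We also show that every $BV$ local minimizer of this integral is real analytic. This extends the theorems of Jenkins \& Serrin and of Bombieri, De Giorgi \& Miranda from $N=1$ to all $N$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We are concerned with maps $u\colon\Omega\to\R^N$, $N\ge1$, solving an elliptic system with Uhlenbeck structure
\begin{equation}\label{system}
 \Div\big(\ba(|Du|)Du\big)=0
\end{equation}
in a domain $\Omega\subset\R^n$, $n\ge2$, in the case where the stress $\ba(|\xi|)\xi$ is bounded. The model is $\ba(r)=(1+r^2)^{-1/2}$. Then \eqref{system} is the Euler--Lagrange system of
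\begin{equation}\label{area}
 \int_\Omega\sqrt{1+|Du|^2}\dx,
\end{equation}
and we call it the \emph{area system}. Since \eqref{area} has linear growth, the direct method yields minimizers only in $BV$. A priori they may jump inside $\Omega$ and may miss their boundary values. Our aim is to prove that they are always smooth in the interior, and that the Dirichlet problem has a solution
\[
 u\in C^\infty(\Omega,\R^N)\cap C^0(\overline\Omega,\R^N)
\]
as soon as $\partial\Omega$ has non-negative mean curvature.

For $N=1$ the area system is the minimal surface equation, and both facts are classical. Jenkins \& Serrin \cite{JS} proved in 1968 that mean convexity is necessary and sufficient for solvability with arbitrary smooth data. The interior gradient bound in all dimensions is due to Bombieri, De Giorgi \& Miranda \cite{BDM}. It was extended to wide classes of equations by Ladyzhenskaya \& Ural'tseva \cite{LU} and Simon \cite{Si}, by iteration with a Sobolev inequality on the graph of $u$. For $N>1$ there is no comparison principle, and the graph of $u$ is not a minimal surface. For the true area of the graph in higher codimension, both solvability and regularity fail, by the examples of Lawson \& Osserman \cite{LO}.

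In the vectorial case, Anzellotti \& Giaquinta \cite{AG} obtained regularity of minimizers of \eqref{area} on an open set of full measure. Everywhere regularity is known for radial integrands whose Hessian is bounded below by $c(1+|\xi|)^{-\gamma}$ with $\gamma<3$; see Bildhauer \cite{Bi} and the related work of Marcellini \& Papi \cite{MP}. Beck \& Schmidt \cite{BS2} proved it for $(1+|\xi|^p)^{1/p}$ with $1<p<2$. The integral \eqref{area} is the limit case $\gamma=3$, $p=2$ of these results. In that case Bildhauer \cite{Bi} found one minimizer in $W^{1,1}$, with a logarithmic gain of integrability, and Beck \& Schmidt \cite{BS1} showed that all minimizers lie in $W^{1,1}$. To the best of our knowledge, it has remained open whether their gradient is locally bounded.

Less is known at the boundary. Beck, Bul\'i\v cek \& Maringov\'a \cite{BBM} constructed globally Lipschitz solutions of scalar problems, under a condition which excludes \eqref{area}. Meyer \cite{Me} proved, under mean convexity conditions and also for systems, that rough boundary data are attained in the sense of traces. We know of no earlier theorem giving a classical solution of the area system with $N>1$ for large data, even in a ball.

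Our starting point comes from systems of $p$-growth with $p>1$. There, convexity of the domain yields gradient bounds without any barriers, because it gives a sign to the boundary integral in a second order energy identity. This was used globally by Cianchi \& Maz'ya \cite{CM}, locally by Banerjee \& Lewis \cite{BL}, and for parabolic systems by B\"ogelein, Duzaar, Liao \& Scheven \cite{BDLS}; see Strunk \cite{St} for $(p,q)$-growth. These works assume superlinear growth and homogeneous boundary data. We show that the method of \cite{BDLS} can replace the barriers of Jenkins \& Serrin, although neither assumption holds here.

\subsection{Statement of the results}
We assume that $\ba\colon\R\to(0,\infty)$ is smooth and even, and that
\begin{equation}\label{ass}
 \frac{m}{(1+r^2)^{3/2}}\le \ba(r)+r\ba'(r)\le\frac{M}{(1+r^2)^{1/2}},
 \qquad r\ba(r)+r^2|\ba''(r)|\le M
\end{equation}
for all $r\ge0$, with constants $0<m\le M$. This is the limit case $\gamma=3$ above, and it contains the area system. The bound on $\ba''$ serves only to quote Lemma~\ref{lem:classical}. A \emph{classical solution} with data $g$ is a solution $u\in C^2(\Omega,\R^N)\cap C^0(\overline\Omega,\R^N)$ of \eqref{system} with $u=g$ on $\partial\Omega$. By $\nu$ we denote the outer unit normal of $\partial\Omega$, and by $H$ the sum of the principal curvatures, which is positive for a ball.

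\begin{theorem}[The Dirichlet problem]\label{thm:dirichlet}
Let $\ba$ satisfy \eqref{ass} and be non-increasing on $[0,\infty)$. Let $\Omega\subset\R^n$ be a bounded domain with smooth boundary and $H\ge0$. Then for every $g\in C^2(\overline\Omega,\R^N)$ there is exactly one classical solution $u$ with data $g$. It is smooth in $\Omega$, and
\[
 \|u\|_{C^{0,1/2}(\overline\Omega)}+\|u\|_{W^{1,2}(\Omega)}\le C
\]
with $C$ depending only on $n,N,\ba,\Omega$ and $\|g\|_{C^2(\overline\Omega)}$. For the area system, the condition $H\ge0$ is also necessary for solvability with all such $g$.
\end{theorem}

To state the interior result we set $F(\xi):=\int_0^{|\xi|}r\ba(r)\,\mathrm dr$ and $f_\infty:=\lim_{r\to\infty}r\ba(r)$.

\begin{definition}
For $u\in BV_{\rm loc}(\Omega,\R^N)$, with Lebesgue decomposition $Du=D^au\dx+D^su$, and a Borel set $A\Subset\Omega$, let
\[
 \cF(u,A):=\int_AF(D^au)\dx+f_\infty|D^su|(A).
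\]
We call $u$ a \emph{local minimizer} if $\cF(u,K)\le\cF(v,K)$ whenever $K\subset\Omega$ is compact and $v\in BV_{\rm loc}(\Omega,\R^N)$ agrees with $u$ outside $K$.
\end{definition}

\begin{theorem}[Everywhere regularity]\label{thm:interior}
Let $\ba$ satisfy \eqref{ass} and let $\Omega\subset\R^n$ be open. Then every local minimizer $u$ is a smooth solution of \eqref{system}, and it is real analytic in the case of the area system. For every ball $B_R(x_o)\Subset\Omega$ we have
\begin{equation}\label{est:main}
 \sup_{B_{R/2}(x_o)}|Du|\le\exp\bigg[C\Big(1+\fint_{B_R(x_o)}|Du|\dx\Big)^2\bigg],
\end{equation}
with $C=C(n,N,m,M)$.
\end{theorem}

\begin{remark}
For the minimal surface equation, barriers also give a Lipschitz bound up to the boundary. We do not know whether this persists for $N>1$, and we do not claim that the exponent $\frac12$ is optimal.
\end{remark}

\subsection{Strategy of the proof}
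We replace $\ba$ by $\ba+\eps$ and prove estimates that are uniform in $\eps$. Let $W=\sqrt{1+|Du|^2}$ and $\bn=(Du,1)/W$.

In the interior we follow the scheme of \cite{BDLS}: a weighted energy estimate for second derivatives, and then a Moser iteration. At linear growth the energy estimate controls only $W|D\bn|^2$, and the Euclidean Sobolev inequality loses a power of $W$. Our observation is that $W|D\bn|$ dominates the product of the area element and the mean curvature of the graph of \emph{each single component} $u^i$. The Michael--Simon inequalities of these $N$ hypersurfaces therefore add up to a Sobolev inequality with weight $W$ and without loss (Lemma~\ref{lem:sobolev}). As in the scalar theory, we then iterate on powers of $\log W$.

At the boundary we apply Grisvard's identity to $w=u-g$ and, as in \cite{BDLS}, discard the curvature term because of its sign. We do this with two weights. The first is $\ba(|Du|)+\eps$. The boundary data then produce an error term of the same order as the energy, which cannot be absorbed directly. This term is a sum of Jacobians, so each summand contains a tangential derivative, and tangential derivatives can be estimated beforehand. The outcome is equi-integrability of $Du$ up to the boundary. The second weight depends only on $x$, and leads to a monotonicity formula for $r^{1-n}\int_{B_r}|Dw|^2$. A trace inequality combines the two facts into a bound for $\int_\Omega|Du|^2$, and the H\"older estimate follows.

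\section{Preliminaries}

\subsection{Properties of the coefficients}\label{sec:notation}
Let $\eps\in[0,1]$. Given a $C^2$ map $u$, we use throughout the abbreviations
\begin{gather*}
 \rho:=|Du|,\qquad W:=\sqrt{1+\rho^2},\qquad \ell:=1+\log W,\qquad \bn:=\frac{(Du,1)}{W}\in\R^{Nn+1},\\
 h:=\ba(\rho)+\eps,\qquad h_1:=h+\rho\ba'(\rho),\qquad \sigma:=hDu,\qquad \mathrm d\mu:=(W+\eps W^2)\dx,
\end{gather*}
and $\kappa:=\frac n{n-1}$. Note that $1\le\ell\le W$. Since $\ba(r)$ is the mean value of $(s\ba(s))'$ over $(0,r)$, assumption \eqref{ass} gives
\begin{equation}\label{h-bounds}
 \frac mW+\eps\le h\le\frac{2M}W+\eps,\qquad
 \frac m{W^3}+\eps\le h_1\le\frac MW+\eps,\qquad
 |\ba'(\rho)|\le\frac{C(\ba)}{W^2}.
\end{equation}
Let $\omega:=Du/\rho$; where $Du=0$, let $\omega$ be any unit matrix. For $\lambda\in\R^{Nn}$ put $\lambda^\perp:=\lambda-(\omega\cdot\lambda)\omega$. We define symmetric bilinear forms on $\R^{Nn}$ and on $\R^n$ by
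\[
 \bB(\lambda,\lambda):=h|\lambda^\perp|^2+h_1(\omega\cdot\lambda)^2,\qquad
 \bC(\zeta,\zeta):=h\big(|\zeta|^2-|\omega\zeta|^2\big)+h_1|\omega\zeta|^2,
\]
and identify them with linear maps. Both are positive and bounded by $2M/W+\eps$, and $\partial_e\sigma=\bB\,\partial_eDu$ for $e\in\R^n$. The second order energy density is
\[
 b:=\sum_{\gamma=1}^n\bB(\partial_\gamma Du,\partial_\gamma Du).
\]
With $\lambda=\partial_eDu$ one computes $W^2|\partial_e\bn|^2=|\lambda^\perp|^2+W^{-2}(\omega\cdot\lambda)^2$. Hence
\begin{equation}\label{b-lower}
 b\ge mW|D\bn|^2+\eps|D^2u|^2,\qquad
 |\nabla\ell|\le\frac{|D^2u|}W\le W|D\bn|\le\sqrt{\frac{Wb}m}.
\end{equation}
We also have
\begin{equation}\label{growth}
 h\rho^2\ge m(W-1)+\eps\rho^2,\qquad h\rho\le M+\eps\rho.
\end{equation}
Together with \eqref{b-lower} and $\ell\le W$, this implies
\begin{equation}\label{LlogL-pointwise}
 (W+\eps W^2)\ell\le C(h\rho^2\ell+W),\qquad
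 h\rho\,(\ell+|\nabla\ell|)\le C(b+W+\eps W^2),
\end{equation}
with $C=C(m,M)$. Finally, for $\zeta\in\R^n$ we set
\[
 |\zeta|_u^2:=|\zeta|^2-W^{-2}|Du\,\zeta|^2 .
\]

\begin{lemma}\label{lem:kato}
Every $C^2$ map $u$ satisfies $\bC(\nabla W,\nabla W)\le2b$ and $|\nabla\ell|_u^2\le2|D\bn|^2$.
\end{lemma}

\begin{proof}
Where $Du=0$ we have $\nabla W=0$. Elsewhere $b=h\rho^2|D\omega|^2+h_1|\nabla\rho|^2$. The symmetry of the second derivatives of $u$ reads
\[
 \partial_\alpha\rho\,\omega^i_\beta-\partial_\beta\rho\,\omega^i_\alpha
 =\rho\,(\partial_\beta\omega^i_\alpha-\partial_\alpha\omega^i_\beta).
\]
Squaring and summing gives $|\nabla\rho|^2-|\omega\nabla\rho|^2\le2\rho^2|D\omega|^2$. Thus $\bC(\nabla\rho,\nabla\rho)\le2b$, and the first claim follows from $\nabla W=\frac\rho W\nabla\rho$. The second claim is the special case $\ba(r)=(1+r^2)^{-1/2}$, $\eps=0$, in which $\bC(\zeta,\zeta)=|\zeta|_u^2/W$ and $b=W|D\bn|^2$.
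\end{proof}

\subsection{A differential geometric identity}
For $\R^N$-valued maps $v,z$ we write
\[
 Y(v,z):=\sum_{i=1}^N\big(D^2v^i-\Delta v^i\,I\big)\nabla z^i,\qquad
 S(v,z):=D^2v\cdot D^2z-\Delta v\cdot\Delta z.
\]
For smooth maps, $\Div Y(v,z)=S(v,z)$. The next lemma is the only place where mean convexity enters the existence proof.

\begin{lemma}\label{lem:grisvard}
Let $\Omega$ be bounded and smooth with $H\ge0$, and let $w\in W^{2,2}\cap W_0^{1,2}(\Omega,\R^N)$.
\begin{enumerate}
\item[(i)] If $g\in C^2(\overline\Omega,\R^N)$ and $h=\ba(|Dw+Dg|)+\eps$, then
\[
 \int_\Omega\big[hS(w,w)+\nabla h\cdot Y(w,w)\big]\dx\le0.
\]
\item[(ii)] Let $\bT:=|Dw|^2I-(Dw)^tDw$. If $0\le\psi\in C^2(\R^n)$, then
\[
 \int_\Omega\psi\,S(w,w)\dx\le\int_\Omega\bT\cdot D^2\psi\dx.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First let $w$ be smooth on $\overline\Omega$. On $\partial\Omega$ we have $Dw=w_\nu\otimes\nu$ and $\Delta w=D^2w(\nu,\nu)+Hw_\nu$. Therefore
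\[
 Y(w,w)\cdot\nu=-H|w_\nu|^2\le0\qquad\text{on }\partial\Omega.
\]
This is the case of Grisvard's identity \cite[(3,1,1,8)]{Gr} used in \cite{BDLS}. The divergence theorem gives (i), and also the same inequality with $\psi$ in place of $h$. Moreover, $\Div\bT=Y(w,w)$ in $\Omega$ and $\bT\nu=0$ on $\partial\Omega$. A second integration by parts gives (ii).

A general $w$ is the $W^{2,2}$-limit of smooth maps $w_k$ vanishing on $\partial\Omega$, as one sees by approximating $\Delta w$ in $L^2$. We may assume that $Dw_k\to Dw$ a.e. Then (ii) passes to the limit. The integrand in (i) is a quadratic form in $(D^2w_k,D^2g)$. Its coefficients converge a.e.\ and are uniformly bounded by \eqref{h-bounds}, so (i) passes to the limit as well.
\end{proof}

\subsection{A Sobolev inequality with weight $W$}
The inequality of Michael \& Simon \cite{MS} states that
\[
 \|f\|_{L^\kappa(\Sigma)}\le c(n)\int_\Sigma\big(|\nabla_\Sigma f|+|H_\Sigma||f|\big)\,\mathrm d\mathcal H^n
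\]
for every smooth hypersurface $\Sigma\subset\R^{n+1}$ with mean curvature $H_\Sigma$ and every $f\in C^1_c(\Sigma)$. No equation is needed for the following consequence.

\begin{lemma}\label{lem:sobolev}
Let $U\subset\R^n$ be open, $u\in C^\infty(U,\R^N)$ and $f\in C^1_c(U)$. Then
\[
 \bigg[\int_U|f|^\kappa W\dx\bigg]^{\frac1\kappa}\le c(n,N)\int_U\big(|\nabla f|_u+|f||D\bn|\big)W\dx.
\]
\end{lemma}

\begin{proof}
Fix $i$ and let $\Sigma$ be the graph of $u^i$. Its area element is $W_i:=\sqrt{1+|\nabla u^i|^2}$. Regarding $f$ as a function on $\Sigma$, we have
\begin{align*}
 W_i^2|\nabla_\Sigma f|^2
 &=|\nabla f|^2+\big[|\nabla u^i|^2|\nabla f|^2-(\nabla u^i\cdot\nabla f)^2\big]\\
 &\le|\nabla f|^2+\sum_{j=1}^N\big[|\nabla u^j|^2|\nabla f|^2-(\nabla u^j\cdot\nabla f)^2\big]
 =W^2|\nabla f|_u^2 .
\end{align*}
The vector $\bn_i:=(\nabla u^i,1)/W$ consists of $n+1$ of the components of $\bn$ and has length $W_i/W$. Hence
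\[
 |H_\Sigma|=\Big|\Div\frac{\nabla u^i}{W_i}\Big|
 \le\sqrt n\,\Big|D\frac{\bn_i}{|\bn_i|}\Big|
 \le\sqrt n\,\frac{|D\bn_i|}{|\bn_i|}\le\sqrt n\,\frac W{W_i}|D\bn|.
\]
The Michael--Simon inequality now yields the claim with $W_i$ instead of $W$ on the left. We sum over $i$ and use $W\le\sum_iW_i$.
\end{proof}

\subsection{Auxiliary lemmata}

\begin{lemma}\label{lem:moser}
Let $0<r_o<s_o<1$, and let $v,\vartheta$ be positive continuous functions on $B_1$. Suppose that
\[
 \bigg[\int_{B_r}v^{\kappa q}\vartheta\dx\bigg]^{\frac1\kappa}\le\frac{Kq}{(s-r)^2}\int_{B_s}v^q\vartheta\dx
\]
for all $q\ge1$ and $r_o\le r<s\le s_o$. Then $\sup_{B_{r_o}}v\le C(n,K,s_o-r_o)\int_{B_{s_o}}v\vartheta\dx$.
\end{lemma}

\begin{proof}
Let $r_j:=r_o+2^{-j}(s_o-r_o)$, and let $A_j$ be the norm of $v$ in $L^{\kappa^j}(B_{r_j},\vartheta\dx)$. Then $A_{j+1}\le[C(4\kappa)^j]^{\kappa^{-j}}A_j$. The product of these factors converges, and we let $j\to\infty$.
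\end{proof}

We shall quote two known results. Part (i) of the first is Uhlenbeck's theorem \cite{Uh}, see also \cite{GM}, followed by Schauder theory. Part (ii) is the standard outcome of the difference quotient method; see \cite[Chapter~8]{Gi}.

\begin{lemma}\label{lem:classical}
Let $\hat\ba$ be smooth and even, with $c\le\hat\ba+r\hat\ba'\le C$ and $r^2|\hat\ba''|\le C$ for some $c,C>0$. Let $u\in W^{1,2}(\Omega,\R^N)$ solve $\Div(\hat\ba(|Du|)Du)=0$ weakly.
\begin{enumerate}
\item[(i)] Then $u$ is smooth in $\Omega$.
\item[(ii)] If $\Omega$ is bounded and smooth, and $u-g\in W^{1,2}_0$ for some $g\in C^2(\overline\Omega,\R^N)$, then $u\in W^{2,2}(\Omega,\R^N)$.
\end{enumerate}
\end{lemma}

\begin{remark}\label{rem:smooth}
The lemma applies to $\hat\ba=\ba+\eps$ with $\eps>0$. It also shows that locally Lipschitz weak solutions of \eqref{system} are smooth. Indeed, on a ball where $|Du|\le L$ we may use $\hat\ba(r)=\ba(r)+\frac1r\int_0^r\chi$, where $\chi$ is smooth and non-decreasing, vanishes on $[0,L]$, and equals $1$ on $[L+1,\infty)$.
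\end{remark}

The second result is the trace inequality of Maz'ya and of Meyers \& Ziemer \cite{MZ}.

\begin{lemma}\label{lem:trace}
Let $f\ge0$ satisfy $\int_{B_r(x_o)}f\dx\le Kr^{n-1}$ for all balls in $\R^n$. Then $\int|z|f\dx\le c(n)K\int|\nabla z|\dx$ for all $z\in W^{1,1}(\R^n)$.
\end{lemma}

\section{A priori estimates for smooth solutions}
In this section $C$ depends only on $n,N,m,M$.

\begin{proposition}\label{prop:apriori}
Let $\ba$ satisfy \eqref{ass}, let $\eps\in[0,1]$, and let $u\in C^\infty(B_R,\R^N)$ solve
\begin{equation}\label{reg-system}
 \Div\big((\ba(|Du|)+\eps)Du\big)=0.
\end{equation}
Then
\[
 \sup_{B_{R/2}}\log W\le C\bigg[\fint_{B_R}(W+\eps W^2)\dx\bigg]^2.
\]
\end{proposition}

The proof occupies the rest of the section. The system is invariant under $u\mapsto u(R\,\cdot)/R$ and under addition of constants. We may therefore assume that $R=1$, that $\mu(B_1)<\infty$, and that $u$ has mean value zero on $B_1$. For $0<r<s<1$, a \emph{cut-off for $(r,s)$} is a function $\phi\in C_c^\infty(B_s,[0,1])$ with $\phi=1$ on $B_r$ and $|\nabla\phi|\le\frac2{s-r}$.

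\subsection{Energy estimates for second order derivatives}

\begin{lemma}\label{lem:energy}
For all $q\ge0$ and $\phi\in C_c^\infty(B_1)$ we have
\[
 \int b\,\ell^q\phi^2\dx\le C\int\ell^q|\nabla\phi|^2\dmu .
\]
\end{lemma}

\begin{proof}
Consider the vector field $V$ with components $V_\alpha:=\sum_\gamma\partial_\gamma\sigma_\alpha\cdot\partial_\gamma u$, where $\sigma_\alpha=h\,\partial_\alpha u$. Since $\Div\partial_\gamma\sigma=0$, we have $\Div V=b$. By the product rule,
\[
 V=hW\nabla W+(Du)^tDu\,\nabla h.
\]
We insert either $\nabla h=\ba'(\rho)\nabla\rho$, or the system in the form $Du\,\nabla h=-h\Delta u$. This gives
\begin{equation}\label{bochner}
 V=W\bC\nabla W=h\,Y(u,u),\qquad \Div V=b .
\end{equation}
Consequently,
\[
 \int b\,\ell^q\phi^2\dx
 =-q\int\ell^{q-1}\phi^2\bC(\nabla W,\nabla W)\dx-2\int\ell^q\phi\,W\bC(\nabla W,\nabla\phi)\dx.
\]
The first term on the right is non-positive. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:kato}, the second is at most
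\[
 2\bigg[\int2b\,\ell^q\phi^2\dx\bigg]^{\frac12}\bigg[\int\ell^q(2MW+\eps W^2)|\nabla\phi|^2\dx\bigg]^{\frac12}.\qedhere
\]
\end{proof}

\subsection{A reverse H\"older type inequality}
Let $q\ge1$, let $\phi$ be a cut-off for $(r,s)$, and put $f:=\ell^q\phi^2$. By Lemma~\ref{lem:kato}, \eqref{b-lower} and $\ell\ge1$,\begin{align*}
 \big(|\nabla f|_u+f|D\bn|\big)W&\le Cq\,\ell^q\phi^2\sqrt{Wb}+2\ell^qW|\nabla\phi|,\\
 |\nabla(\eps W^2f)|&\le Cq\,\ell^q\phi^2\sqrt{\eps W^2b}+2\ell^q\eps W^2|\nabla\phi|.
\end{align*}
By Lemma~\ref{lem:energy}, the integrals of both right-hand sides are at most $\frac{Cq}{s-r}\int_{B_s}\ell^q\dmu$. We apply Lemma~\ref{lem:sobolev} to $f$, and the usual Sobolev inequality to $\eps W^2f$. Since $\eps W^2\le W+(\eps W^2)^\kappa$, we obtain
\[
 \bigg[\int_{B_r}\ell^{\kappa q}\dmu\bigg]^{\frac1\kappa}\le\frac{Cq}{s-r}\int_{B_s}\ell^q\dmu .
\]
Lemma~\ref{lem:moser} turns this into
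\begin{equation}\label{sup-ell}
 \sup_{B_{1/2}}\ell\le C\int_{B_{5/8}}\ell\dmu .
\end{equation}

\subsection{The starting integral of the iteration}
To estimate the right-hand side of \eqref{sup-ell}, we first bound $v:=\sqrt{1+|u|^2}$. Let $q\ge1$ and let $\phi$ be a cut-off for $(r,s)$. We test \eqref{reg-system} with $uv^{q-1}\phi^2$ and drop the non-negative term $(q-1)hv^{q-1}|\nabla v|^2\phi^2$. This gives
\[
 \int h\rho^2v^{q-1}\phi^2\dx\le2\int h\rho\,v^q\phi|\nabla\phi|\dx .
\]
By \eqref{growth} and Young's inequality,
\[
 \int(\rho+\eps\rho^2)v^{q-1}\phi^2\dx\le\frac C{(s-r)^2}\int_{B_s}v^q(1+\eps v)\dx .
\]
Since $|\nabla v|\le\rho$ and $v^q\rho\le v^{q-1}\rho^2+v^{q+1}$, it follows that
\[
 \int\big|\nabla\big(v^q(1+\eps v)\phi^2\big)\big|\dx\le\frac{Cq}{(s-r)^2}\int_{B_s}v^q(1+\eps v)\dx .
\]
By Sobolev's inequality, Lemma~\ref{lem:moser} applies with $\vartheta=1+\eps v\le\vartheta^\kappa$. Using also Poincar\'e's inequality in $L^1$ and in $L^2$, we find
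\begin{equation}\label{sup-u}
 \sup_{B_{3/4}}v\le C\int_{B_1}(v+\eps v^2)\dx\le C\mu(B_1).
\end{equation}

Now let $\phi$ be a cut-off for $(\frac58,\frac34)$. Testing \eqref{reg-system} with $u\ell\phi^2$ gives
\[
 \int h\rho^2\ell\phi^2\dx\le\int|u|\,h\rho\,\big(\phi^2|\nabla\ell|+2\ell|\nabla\phi|\big)\dx .
\]
We have $h\rho\ell\le MW+\eps W^2$. Hence \eqref{LlogL-pointwise}, Lemma~\ref{lem:energy} with $q=0$, and \eqref{sup-u} yield
\[
 \int_{B_{5/8}}\ell\dmu\le C\sup_{B_{3/4}}v\,\bigg[\mu(B_1)+\int b\phi^2\dx\bigg]\le C\mu(B_1)^2 .
\]
Together with \eqref{sup-ell}, this proves Proposition~\ref{prop:apriori}.\qed

\section{Regularization and estimates up to the boundary}\label{sec:boundary}
Here the assumptions of Theorem~\ref{thm:dirichlet} are in force. Constants may depend on $n,N,\ba,\Omega$ and $\|g\|_{C^2}$, but not on $\eps$.

\subsection{The regularized problems}
For $\eps\in(0,1]$ let $F_\eps(\xi):=F(\xi)+\frac\eps2|\xi|^2$, and let $u=u_\eps$ be the unique minimizer of $\int_\Omega F_\eps(Du)\dx$ in $g+W_0^{1,2}(\Omega,\R^N)$. It solves \eqref{reg-system}. By Lemma~\ref{lem:classical}, it is smooth in $\Omega$ and
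\[
 w:=u-g\in W^{2,2}\cap W^{1,2}_0(\Omega,\R^N).
\]
In particular, $\sigma\in W^{1,2}(\Omega)$ and $b\in L^1(\Omega)$. We compare $u$ with $g$, and with the projection of $u$ onto the ball of radius $\max|g|$ in $\R^N$. Since $F(Du)\ge m(W-1)$, this shows that
\begin{equation}\label{basic}
 \mu(\Omega)+\sup_\Omega|w|\le C .
\end{equation}
The goal of this section is the following Morrey estimate.

\begin{proposition}\label{prop:morrey}
For all $x_o\in\R^n$ and $r>0$ we have $\int_{\Omega\cap B_r(x_o)}W^2\dx\le Cr^{n-1}$.
\end{proposition}

\subsection{Tangential derivatives}
We extend $\nu$ to a smooth vector field on $\R^n$. The fields $\tau_\alpha:=e_\alpha-\nu_\alpha\nu$ are tangent to $\partial\Omega$, and we set
\[
 b_{\rm T}:=\sum_{\alpha=1}^n\bB(\partial_{\tau_\alpha}Du,\partial_{\tau_\alpha}Du).
\]

\begin{lemma}\label{lem:tangential}
We have $\int_\Omega b_{\rm T}\dx\le C$.
\end{lemma}

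\begin{proof}
Let $\tau$ be one of the fields $\tau_\alpha$, and put $P:=\partial_\tau Du$. Then $z:=\partial_\tau w$ lies in $W^{1,2}_0(\Omega,\R^N)$, and $Dz=P+Q$ with $|Q|\le CW$. Since $\Div\sigma^i=0$, the vector field
\[
 Z^i:=\partial_\tau\sigma^i+(\Div\tau)\sigma^i-(\sigma^i\cdot\nabla)\tau\in L^2(\Omega,\R^n)
\]
is the divergence of the antisymmetric matrix $\sigma^i\otimes\tau-\tau\otimes\sigma^i$. It is therefore divergence free, and $\int_\Omega Z\cdot Dz\dx=0$. We can write $Z=\bB P+\sigma K$ with a smooth $n\times n$ matrix field $K$ depending only on $\tau$. Thus
\[
 \int_\Omega\bB(P,P)\dx=-\int_\Omega\big[\bB(P,Q)+\sigma K\cdot Q+\sigma K\cdot\partial_\tau Du\big]\dx .
\]
In the last term we integrate by parts along $\tau$. There is no boundary term, because $\tau\cdot\nu=0$. We get
\[
 -\int_\Omega\sigma K\cdot\partial_\tau Du\dx
 =\int_\Omega\big[\bB(P,Du\,K^t)+\sigma(\partial_\tau K+K\Div\tau)\cdot Du\big]\dx .
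\]
For every matrix $\lambda$ with $|\lambda|\le CW$, both $\bB(\lambda,\lambda)$ and $|\sigma||\lambda|$ are bounded by $C(W+\eps W^2)$. Young's inequality for the form $\bB$ now gives $\int_\Omega\bB(P,P)\dx\le C\mu(\Omega)\le C$.
\end{proof}

\subsection{A global energy estimate}
We now use mean convexity for the first time.

\begin{lemma}\label{lem:LlogL}
We have $\int_\Omega(b+W\ell)\dx\le C$.
\end{lemma}

\begin{proof}
By \eqref{bochner}, $b=hS(u,u)+\nabla h\cdot Y(u,u)$ in $\Omega$. Moreover,
\begin{align*}
 S(w,w)&=S(u,u)-2S(u,g)+S(g,g),\\
 Y(w,w)&=Y(u,u)-Y(u,g)-Y(g,w).
\end{align*}
Lemma~\ref{lem:grisvard}(i) therefore gives
\begin{equation}\label{split}
 \int_\Omega b\dx\le\int_\Omega\big[2hS(u,g)-hS(g,g)+\nabla h\cdot Y(g,w)\big]\dx+\int_\Omega\nabla h\cdot Y(u,g)\dx .
\end{equation}
We have $|\nabla h|\le C|D^2u|/W^2$ and $|Y(g,w)|\le CW$. By \eqref{b-lower}, the bracket is at most
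\[
 C\big(1+W^{-1}|D^2u|+\eps|D^2u|\big)\le C\big(1+\sqrt{Wb}\big).
\]

The last integral in \eqref{split} is the critical one. For $e,e'\in\R^n$ consider the matrix
\[
 J(e,e'):=\partial_eh\,\partial_{e'}Du-\partial_{e'}h\,\partial_eDu,
\]
which is bilinear and antisymmetric in $(e,e')$. Then
\[
 \nabla h\cdot Y(u,g)=\sum_{\alpha,\beta}\big(\partial_\alpha h\,\partial_\beta\partial_\alpha u-\partial_\beta h\,\partial_\alpha\partial_\alpha u\big)\cdot\partial_\beta g
 =\sum_{\alpha,\beta}\big(J(e_\alpha,e_\beta)e_\alpha\big)\cdot\partial_\beta g .
\]
Let $\lambda=\partial_eDu$ and $\tilde\lambda=\partial_{e'}Du$. Since $\partial_eh=\ba'(\rho)\,\omega\cdot\lambda$, the components of $J$ in the direction $\omega$ cancel:
\[
 J(e,e')=\ba'(\rho)\big[(\omega\cdot\lambda)\tilde\lambda^\perp-(\omega\cdot\tilde\lambda)\lambda^\perp\big].
\]
By \eqref{h-bounds} we have $|\ba'(\rho)|\le C\sqrt{hh_1}$, and so
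\[
 |J(e,e')|\le C\,\bB(\lambda,\lambda)^{\frac12}\,\bB(\tilde\lambda,\tilde\lambda)^{\frac12}.
\]
Because $J(\nu,\nu)=0$, we have $J(e_\alpha,e_\beta)=J(\tau_\alpha,e_\beta)+\nu_\alpha J(\nu,\tau_\beta)$. It follows that $|\nabla h\cdot Y(u,g)|\le C\sqrt{b_{\rm T}b}$. Now \eqref{split}, Young's inequality, \eqref{basic} and Lemma~\ref{lem:tangential} give
\[
 \int_\Omega b\dx\le C\int_\Omega(W+b_{\rm T})\dx\le C .
\]

Finally, we test \eqref{reg-system} with $w\ell$. This map lies in $W_0^{1,2}$, because $w$ is bounded and $Du\in W^{1,2}\subset L^q$ for some $q>2$. We obtain
\[
 \int_\Omega h\rho^2\ell\dx\le C\int_\Omega h\rho\,(\ell+|\nabla\ell|)\dx ,
\]
and \eqref{LlogL-pointwise} yields $\int_\Omega W\ell\dx\le C$.
\end{proof}

\subsection{A monotonicity formula}
Let $\bE:=\int_\Omega W^2\dx$. This quantity is finite and at least $|\Omega|$, but so far it may depend on $\eps$. The computation below is modeled on the monotonicity formula for minimal submanifolds, with $\bT$ in the role of the projection onto an $(n-1)$-plane.

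\begin{lemma}\label{lem:monotone}
For all $x_o\in\R^n$ and $r>0$ we have
\[
 \int_\Omega\frac{|D^2u|^2}{W^2}\dx+r^{1-n}\int_{\Omega\cap B_r(x_o)}W^2\dx\le C\bE .
\]
\end{lemma}

\begin{proof}
Since $\ba$ is non-increasing, $\theta:=h_1/h\le1$. By \eqref{h-bounds}, $\theta\ge\frac m{2M}W^{-2}$. The system $h\Delta u=-Du\,\nabla h$ gives $|\Delta u|\le(1-\theta)|D^2u|$, whence
\[
 S(u,u)\ge\theta|D^2u|^2\ge\frac m{2M}\frac{|D^2u|^2}{W^2}.
\]
Therefore
\[
 S(w,w)\ge S(u,u)-C|D^2u|-C\ge\frac m{4M}\frac{|D^2u|^2}{W^2}-CW^2 .
\]
By Lemma~\ref{lem:grisvard}(ii), every $\psi\ge0$ of class $C^2$ satisfies
\begin{equation}\label{weighted}
 \frac m{4M}\int_\Omega\psi\frac{|D^2u|^2}{W^2}\dx\le\int_\Omega\bT\cdot D^2\psi\dx+C\int_\Omega\psi W^2\dx .
\end{equation}
The choice $\psi=1$ bounds the first term in the lemma.

For the second term, assume that $x_o=0$ and let $0<r\le1$. Put $\eta(t):=(1-t)_+^3$ and $\psi(x):=\eta(t)$ with $t=|x|^2/r^2$. Define
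\[
 I(r):=-\int_\Omega\eta'(t)|Dw|^2\dx,\qquad\text{so that}\qquad
 rI'(r)=2\int_\Omega t\eta''(t)|Dw|^2\dx .
\]
We have $\operatorname{trace}\bT=(n-1)|Dw|^2$, $\bT x\cdot x\le|Dw|^2|x|^2$ and $\eta''\ge0$. Hence
\[
 \int_\Omega\bT\cdot D^2\psi\dx
 \le\frac2{r^2}\int_\Omega\big[(n-1)\eta'(t)+2t\eta''(t)\big]|Dw|^2\dx
 =\frac2{r^2}\big[rI'-(n-1)I\big].
\]
Since $\eta\le-\eta'$ on $[0,\infty)$, we also have $\int_\Omega\psi W^2\dx\le C(I+r^n)$. Thus \eqref{weighted} implies
\[
 (r^{1-n}I)'\ge-Cr^{2-n}(I+r^n)\ge-C(r^{1-n}I+1).
\]
In other words, $\mathrm e^{Cr}(r^{1-n}I(r)+1)$ is non-decreasing on $(0,1]$, and so $I(r)\le C\bE r^{n-1}$. As $-\eta'\ge1$ on $[0,\frac14]$, this proves the claim for radii up to $\frac12$. For larger radii it is trivial.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:morrey}]
By Lemma~\ref{lem:monotone}, it suffices to show that $\bE\le C$. From $\int_\Omega|Dw|^2\dx=-\int_\Omega w\cdot\Delta w\dx$ and the same lemma we get
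\[
 \bE\le C+C\int_\Omega|w||D^2u|\dx\le C+C\bE^{\frac12}\bigg[\int_\Omega|w|^2W^2\dx\bigg]^{\frac12}.
\]
Since $|w|\le C$, this yields
\begin{equation}\label{E-bound}
 \bE\le C+C\int_\Omega|w|W^2\dx .
\end{equation}
Let $d:=\dist(\cdot,\partial\Omega)$ and $U_s:=\{x\in\Omega:d(x)<s\}$, where $s>0$ is so small that $U_{2s}$ lies in a fixed tubular neighborhood of $\partial\Omega$. We apply Lemma~\ref{lem:trace} with $f=W^2$ and $z=|w|\min\{1,(2-d/s)_+\}$, both extended by zero. By Lemma~\ref{lem:monotone},
\[
 \int_{U_s}|w|W^2\dx\le C\bE\int_{U_{2s}}\Big(|Dw|+\frac{|w|}s\Big)\dx\le C\bE\int_{U_{2s}}W\dx .
\]
In the last step we integrated along the normals, using $w=0$ on $\partial\Omega$. For every $L>1$, Lemma~\ref{lem:LlogL} gives
\[
 \int_{U_{2s}}W\dx\le CLs+\frac C{\log L}.
\]
We choose first $L$ and then $s$, both independently of $\eps$, so that $U_s$ contributes at most $\frac12\bE$ to the right-hand side of \eqref{E-bound}. On $\Omega\setminus U_s$ we have $W\le C(s)$ by Proposition~\ref{prop:apriori} and \eqref{basic}. Hence $\bE\le C+\frac12\bE$.
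\end{proof}

\section{Proofs of the theorems}

\subsection{Proof of Theorem~\ref{thm:dirichlet}}
\emph{Existence.} By Proposition~\ref{prop:morrey} and Morrey's Dirichlet growth theorem, the maps $u_\eps-g$, extended by zero, are bounded in $W^{1,2}(\R^n)\cap C^{0,1/2}(\R^n)$. By Proposition~\ref{prop:apriori} and \eqref{basic}, the gradients $Du_\eps$ are uniformly bounded on compact subsets of $\Omega$. Along a sequence $\eps\downarrow0$ we therefore have $u_\eps\to u$ uniformly on $\overline\Omega$ and weakly in $W^{1,2}$. The limit lies in $g+W^{1,2}_0$, is locally Lipschitz in $\Omega$, and satisfies the asserted estimate. For $\varphi\in C_c^\infty(\Omega,\R^N)$, lower semicontinuity and the minimality of $u_\eps$ give
\[
 \int_\Omega F(Du)\dx\le\liminf_{\eps\downarrow0}\int_\Omega F_\eps(Du_\eps)\dx\le\int_\Omega F(Du+D\varphi)\dx .
\]
Thus $u$ solves \eqref{system} weakly, and it is smooth by Remark~\ref{rem:smooth}.

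\emph{Uniqueness.} Let $u,v$ be classical solutions with the same data. Put $\phi_s:=\min\{1,(d/s-1)_+\}$, so that $\int_\Omega|\nabla\phi_s|\dx\le C$ for small $s$. We test both systems with $(u-v)\phi_s$. Since $|DF|\le M$,
\[
 \int_\Omega\big(DF(Du)-DF(Dv)\big)\cdot(Du-Dv)\,\phi_s\dx\le C\sup_{U_{2s}}|u-v|.
\]
The right-hand side tends to zero as $s\downarrow0$. By strict convexity $Du=Dv$, and so $u=v$.

\emph{Necessity.} Suppose that $H<0$ somewhere. By \cite{JS}, there is a function $g^1\in C^2(\overline\Omega)$ for which the minimal surface equation has no classical solution. Assume that $u$ is a classical solution of the area system with data $(g^1,0,\dots,0)$. Each component solves the linear equation $\Div(W^{-1}\nabla u^i)=0$, so $u^2=\dots=u^N=0$ by the maximum principle. Then $u^1$ solves the minimal surface equation with data $g^1$, a contradiction.\qed

\subsection{Proof of Theorem~\ref{thm:interior}}
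All balls are centered at $x_o$. Let $g_k$ be mollifications of $u$ with radii tending to zero, chosen so that $\sum_k\|g_k-u\|_{L^1(B_R)}<\infty$. For a.e.\ $r\in(0,R)$, the ball $B:=B_r$ has the following properties: $|Du|(\partial B)=0$, both traces of $u$ on $\partial B$ equal the restriction of $u$, and $g_k\to u$ in $L^1(\partial B)$. We fix such a ball. Jensen's inequality and the bound $F(\xi+\lambda)\le F(\xi)+f_\infty|\lambda|$ give
\[
 \limsup_{k\to\infty}\int_BF(Dg_k)\dx\le\cF(u,\overline B)=\cF(u,B).
\]
Choose $\eps_k\downarrow0$ with $\eps_k\int_B|Dg_k|^2\dx\to0$. Let $u_k$ minimize $\int_BF_{\eps_k}(Dv)\dx$ among all $v\in g_k+W_0^{1,2}(B,\R^N)$; it is smooth in $B$. We compare $u$ with the map that equals $u_k$ in $B$ and $u$ elsewhere:
\[
 \cF(u,B)\le\int_BF(Du_k)\dx+f_\infty\int_{\partial B}|g_k-u|\,\mathrm d\mathcal H^{n-1}=\int_BF(Du_k)\dx+o(1).
\]
Let $G(\xi,\lambda):=F(\xi)-F(\lambda)-DF(\lambda)\cdot(\xi-\lambda)\ge0$. Testing the system for $u_k$ with $g_k-u_k$, we obtain
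\[
 \int_B\Big[G(Dg_k,Du_k)+F(Du_k)+\frac{\eps_k}2|Du_k|^2\Big]\dx\le\int_BF_{\eps_k}(Dg_k)\dx\le\cF(u,B)+o(1).
\]
The last two displays show that
\begin{equation}\label{bregman}
 \int_BG(Dg_k,Du_k)\dx\to0 .
\end{equation}
The last one, together with $m(W-1)\le F\le M|\cdot|$ and Proposition~\ref{prop:apriori}, also shows that
\begin{equation}\label{uk-bound}
 \limsup_{k\to\infty}\sup_{B_{r/2}}|Du_k|\le L:=\exp\bigg[C\Big(1+\frac{|Du|(B)}{|B|}\Big)^2\bigg].
\end{equation}

The function $G(\cdot,\lambda)$ is convex, and its Hessian is uniformly positive on bounded sets. Hence, for $|\lambda|\le L+1$,
\[
 G(\xi,\lambda)\ge c(m,L)\min\big\{|\xi-\lambda|^2,|\xi-\lambda|\big\}.
\]
By \eqref{bregman} and \eqref{uk-bound}, $Dg_k-Du_k\to0$ in $L^1(B_{r/2})$. Since $Dg_k\to Du$ in the sense of distributions, the same is true of $Du_k$ on $B_{r/2}$. Therefore, on $B_{r/2}$ the measure $Du$ is a function with $|Du|\le L$.

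As the ball $B_R(x_o)\Subset\Omega$ was arbitrary, $u$ is locally Lipschitz in $\Omega$, and \eqref{est:main} follows on letting $r\uparrow R$. A locally Lipschitz local minimizer solves \eqref{system} weakly, and is smooth by Remark~\ref{rem:smooth}. For the area system the coefficients are real analytic, and then so is $u$ by \cite[Chapter~6]{Mo}.\qed

\end{document}
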